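# The biharmonic Dirichlet problem in dimension eight, and sharp bounds for biharmonic capacitary potentials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $m\ge2$ and $n>2m$. Let $G_\Omega$ be the Dirichlet Green function of $(-\Delta)^m$ in a bounded open set $\Omega\subset\mathbb R^n$, and let $U_K$ be the $m$-harmonic capacitary potential of a compact set $K$. Consider four statements.

- **(A)** $U_K\le2$ for every $K$.
- **(B)** $|G_\Omega(x,x')|\le C(m,n)|x-x'|^{2m-n}$ for every $\Omega$.
- **(C)** For every $\Omega$ and $g\in C_c^\infty(\Omega)$, the solution $u\in H^m_0(\Omega)$ of $(-\Delta)^mu=g$ is bounded.
- **(D)** All these solutions tend to zero at $0\in\partial\Omega$ whenever
$$\int_0^1\frac{\operatorname{cap}_m(\overline{B_r}\setminus\Omega)}{\operatorname{cap}_m(\overline{B_r})}\frac{dr}r=\infty.\tag{1}$$

**Known results.** Maz'ya proved (A)–(D) for $n\le 2m+2$ and for $(m,n)=(2,7)$; see [2, 3, 4]. His method rests on a weighted positivity property, which fails for $\Delta^2$ when $n\ge8$. He asked what happens in the other dimensions, and whether the constant $2$ is optimal ([5, Problems 32–34]; see also [1, §1]). Li [1] recently disproved (A)–(D) in all the other cases except $(m,n)=(2,8)$, which was left open.

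**New results.** We settle that case: (A), (B) and (C) are true, and (D) is false. For $m=2$ we also find the optimal constant in (A) in every dimension where (A) holds.

From now on $m=2$, except in the Corollary. Let $\mathcal H$ be the completion of $C_c^\infty(\mathbb R^n)$ in the norm $\|\Delta\cdot\|_2$. Thus $U_K$ is the element of least norm in the closure of the set of test functions equal to $1$ near $K$. Let $\Gamma(x)=c_n|x|^{4-n}$ be the fundamental solution of $\Delta^2$.

**Theorem 1.** *Let $5\le n\le8$. For every compact $K$ and every bounded open $\Omega$,*
$$0\le U_K\le\frac n4,\qquad -\frac{n-4}4\,\Gamma(x-x')\le G_\Omega(x,x')\le\Gamma(x-x').$$
*All constants are optimal. In particular, in $\mathbb R^8$ we have $|G_\Omega(x,x')|\le(16\pi^4)^{-1}|x-x'|^{-4}$, and the solution $u\in H^2_0(\Omega)$ of $\Delta^2u=g$ is bounded whenever $g\in L^p(\Omega)$ with $p>2$.*

**Theorem 2.** *There are a bounded connected open set $\Omega\subset\mathbb R^8$ with $0\in\partial\Omega$ satisfying (1), and $0\le g\in C_c^\infty(\Omega)$, such that the solution $u\in H_0^2(\Omega)$ of $\Delta^2u=g$ has no limit along a nontangential sequence tending to $0$.*

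Together with the results of Maz'ya and Li, this gives a complete classification.

**Corollary.** *Each of (A), (B), (C) holds if and only if $n\le2m+2$ or $(m,n)\in\{(2,7),(2,8)\}$. Statement (D) holds if and only if $n\le2m+2$ or $(m,n)=(2,7)$.*

The main work is the following maximum principle.

**Theorem 3.** *Let $5\le n\le8$. Suppose that $u\in C^\infty(\mathbb R^n)$ is real, $\Delta^2u$ has compact support, $u\Delta^2u\le0$, and $u\to1$ at infinity. Then $-\frac{n-4}4\le u\le1$.*

Following Maz'ya, we integrate $u\Delta^2u$ against a radial weight in logarithmic coordinates. The new point is that the weight depends on $u$. It is built around the zeros of the spherical mean of $u$, and for $n=8$ it also depends on the size of that mean. The optimality statements and Theorem 2 use Li's constructions. Terminating decimals below are exact rational numbers, and no machine computation is needed.

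## 2. Two weighted formulas

Put $a=n-4$ and $t=\log|x|$. Primes and $\partial$ denote $d/dt$. Expand $u$ in real spherical harmonics, orthonormal for the normalized measure on the sphere. On a coefficient of degree $k$, the operator $|x|^4\Delta^2$ acts as
$$L_k=\big((\partial+\tfrac a2)^2-\alpha_k^2\big)\big((\partial+\tfrac a2)^2-\alpha_{k+2}^2\big),\qquad\alpha_k=k+\tfrac a2.$$
Let $y(t)$ be the spherical mean of $u$, and write
$$L=L_0=\partial^4+2a\partial^3+(a^2-2a-4)\partial^2-2a(a+2)\partial .$$

By Liouville's theorem, $u=1+\Gamma*\Delta^2u$. Hence, in these coordinates, $u$ converges to constants as $t\to\pm\infty$, exponentially and with all derivatives. For every bounded weight $\psi(t)>0$, the hypothesis $u\Delta^2u\le0$ gives
$$\int_{\mathbb R}\psi\,yLy+\Sigma(\psi)\le0,\qquad\Sigma(\psi):=\sum_w\int_{\mathbb R}\psi\,wL_kw,\tag{2}$$
where $w$ runs over the coefficients of all degrees $k\ge1$.

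**Lemma 4.** *Suppose that $\nu=\frac12(a-\psi'/\psi)$ is Lipschitz and $0\le\nu\le\alpha_1$. For $\lambda\in\mathbb R$ put*
$$c_1=\alpha_1^2+\alpha_3^2-\lambda-2\nu^2,$$
$$c_0=\alpha_1^2\alpha_3^2-\tfrac14\lambda^2-(\alpha_1^2+\alpha_3^2-2\lambda)\nu^2-3\nu^4-\nu'^2 .$$
*Then for $k\ge1$ and $W=\sqrt\psi\,w$ we have $\int\psi wL_kw\ge\int(c_1W'^2+c_0W^2)$.*

*Proof.* Conjugation by $\sqrt\psi$ turns $\partial+a/2$ into $\partial+\nu$. So the left side equals
$$\int (W''+\nu^2W)^2-(2\nu W'+\nu'W)^2+(\alpha_k^2+\alpha_{k+2}^2)(W'^2-\nu^2W^2)+\alpha_k^2\alpha_{k+2}^2W^2 .$$
Since $0\le\nu\le\alpha_1$, the integrand is smallest for $k=1$. After adding $((2\nu^2-\lambda)WW')'$, that integrand becomes $(W''+(2\nu^2-\lambda/2)W)^2+c_1W'^2+c_0W^2$. ∎

We will use the usual Riccati test, with a dot for $d/d\tau$. Suppose that on $[0,T]$
$$c_1>0,\qquad\rho^2\le c_1(c_0+\dot\rho),\qquad\rho(0)=0\ge\rho(T).\tag{3}$$
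Adding the derivative of $\rho W^2$ shows that $\int_0^T(c_1\dot W^2+c_0W^2)\,d\tau\ge0$. If $T=\infty$ and $W$ decays, boundedness of $\rho$ replaces the condition at $T$.

For the radial part we use a Jacobi-type substitution. Let $f,v$ be positive on an open interval $I$ and smooth up to its finite endpoints. Let $L^*$ be the formal adjoint of $L$. Define
$$M=fv,\qquad\mu=\frac{M'}M,\qquad\ell=\Big(\log\frac vf\Big)',\qquad E=a-\ell,\qquad R=\tfrac12(vLf+fL^*v),$$
$$N=-2\mu'-\tfrac12\mu^2-\tfrac32\ell^2+3a\ell+4+2a-a^2,$$
$$\begin{aligned}-2H={}&vf'''-v'f''+v''f'-v'''f+2a(vf''-v'f'+v''f)\\&+(a^2-2a-4)(vf'-v'f)-2a(a+2)vf .\end{aligned}$$
Note that $2H'=fL^*v-vLf$.

At a finite endpoint, assume that $f$ and $v$ have simple zeros, that $y=0$, and that $\ell=-2$. There $\ell=\frac12(v''/v'-f''/f')$, so $H=(a+2)f'v'$. At an infinite endpoint, assume that $f$ and $v$ tend to positive constants, exponentially and with all derivatives.

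**Lemma 5.** *Let $\chi>0$ be bounded, with $\theta=\chi'/\chi$ bounded and Lipschitz. Put $\psi=\chi v/f$ and $\zeta=\pm y/f$. Then*
$$\int_I\psi\,yLy=[\mathcal B]_{\partial I}+\int_I\chi\big\{MQ+(\theta H+R)\zeta^2\big\},$$
*where, with $X=2\theta\zeta'+(\theta'+\theta^2)\zeta$,*
$$Q=\zeta''(\zeta''+X)+N\zeta'(\zeta'+\theta\zeta)+E(\zeta'X-\theta\zeta\zeta'').$$
*At a finite endpoint $\mathcal B=-\psi\big(y'y''+(a+2-f''/f')y'^2\big)$. At an infinite endpoint $\mathcal B=-a(a+2)\lim\psi y^2$.*

*Proof.* Comparison of coefficients gives
$$vL(f\zeta)=(M\zeta'')''+(ME\zeta')''+(ME\zeta'')'-(MN\zeta')'-2H\zeta'+(vLf)\zeta .$$
Multiply by $\chi\zeta$ and integrate by parts, using $(\chi\zeta)''=\chi(\zeta''+X)$. At a finite endpoint $M$ and $ME$ vanish to second order, and $MN=2f'v'$. The boundary term there is therefore $-\chi f'v'(2\zeta\zeta'+(a+2)\zeta^2)$, which equals $\mathcal B$. At infinity only $-\chi H\zeta^2$ survives. ∎

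## 3. Proof of Theorem 3 for $n=5,6,7$

By translation, it suffices to bound $u(0)$. Take $\lambda=4a+1$ in Lemma 4.

For $\psi=f=v=1$, the constants $c_0$, $c_1$ and $N=4+2a-a^2$ are positive. So (2) and the two lemmas give $u(0)^2\le1$. This is Maz'ya's argument.

Now suppose $u(0)<0$. Then $y$ has a zero, and after a dilation $y(0)=0$. Put $r=e^{-|t|}$, and set
$$f=\tfrac a4(1-r^2),\qquad v=1-\tfrac n4r^a+\tfrac a4r^{a+2}\qquad(t<0).$$
For $t>0$ interchange these two formulas. Let $\psi=v/f$. From both sides $\psi(0)=1$ and $\ell(0)=-2$. Also $\psi(-\infty)=4/a$ and $\psi(+\infty)=a/4$.

**Radial part.** On both half-lines,
$$\tfrac4aMN=4+2a-a^2+(a+2)^2r^2-\tfrac{a+2}2r^a(n+4r^2-ar^4).$$
For $a=1,2,3$ this is at least $5-\frac{15}2r+3r^2$, $4$ and $1$ respectively, so it is positive. The boundary terms at $0$ cancel, because $f''/f'=2$ on both sides. Lemma 5 with $\chi=1$ gives
$$\int\psi\,yLy\ge a(a+2)\Big(\frac4a\,u(0)^2-\frac a4\Big).\tag{4}$$

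**Nonradial part.** For $t<0$ we have $\psi=\frac4ah(r)$, where for $a=1,2,3$ respectively
$$h=\frac1{1+r}-\frac r4,\qquad h=1-\frac{r^2}2,\qquad h=1+\frac{r^2}{1+r}-\frac34r^3 .$$
Put $h_j=-(r\,d/dr)^jh$, $d=h_1/(2h)$ and $D=r^a$. On both half-lines, $\nu=a/2+d$ and $|\nu'|=|2d^2+h_2/(2h)|$. Differentiation gives the following bounds.

- For $a=1$: $0\le h_2\le h_1\le2rh$. Hence $0\le d\le D$ and $|\nu'|\le3D$.
- For $a=2$: $h_2=2h_1=2D$ and $h\ge\frac12$. Hence $0\le d\le D$ and $|\nu'|\le4D$.
- For $a=3$: $h\ge\frac34$, $-\frac14\le h_1\le\frac32D$ and $-\frac14\le h_2\le\frac{23}4D$. Hence $-\frac16\le d\le D$ and $|\nu'|\le(1+35D)/6$.

The resulting lower bounds for $c_1$ and $c_0$ are concave in $D$. Evaluating them at $D=0$ and $D=1$ gives $c_1>0$ and
$$c_1\ge9(1-D),\qquad c_0\ge A_0(1-D)-A_1D,$$
with $(A_0,A_1)=(20,13),(38,29),(67,72)$ respectively. In each case $A_1^2\le9a^2A_0$. So the Riccati test applies on each half-line, with $\tau=|t|$ and $\rho=A_1(1-D)/a$.

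Thus $\Sigma(\psi)\ge0$, and (2) and (4) give $u(0)\ge-a/4$. ∎

## 4. Proof of Theorem 3 for $n=8$

Suppose that $\sup|u|>1$. The supremum is attained. After translating and multiplying $u$ by a positive constant, we may assume
$$|u|\le1,\qquad|u(0)|=1,\qquad u\to u_\infty\in(0,1)\ \text{ at infinity}.\tag{5}$$
We construct a weight that violates (2). In this section $x$ denotes a number in $[0,1]$.

### 4.1. The weight

The zero set of $y$ is compact. Let $t_1$ be the first zero, and let $t_{j+1}$ be the first zero in $[t_j+\log2,\infty)$, as long as there is one. These finitely many *knots* divide $\mathbb R$ into *gaps*. If $y$ has no zero, the only gap is $\mathbb R$.

On a gap $(t_-,t_+)$ put
$$\sigma=e^{-2(t-t_-)},\qquad s=e^{2(t-t_+)},\qquad\xi=\max(s,\sigma),\qquad\eta=\min(s,\sigma).$$
Here $\sigma=0$ if $t_-=-\infty$, and $s=0$ if $t_+=\infty$. The product $\kappa=s\sigma$ is a constant in $[0,\frac14]$. By construction, $y$ has no zero in the interval where $\xi\le\frac14$.

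For $1\le b\le\frac{29}{28}$ define
$$h(x)=1+x-bx^2,\qquad F(x)=(1-x)h(x)=1-(1+b)x^2+bx^3,\qquad\delta(x)=\frac{2+x}{h(x)}-2 .$$
The function $F$ decreases on $[0,1]$. If $h=(1-r_1x)(1-r_2x)$, then $\delta+2=\sum_i(1-r_ix)^{-1}$, so $\delta$ is convex. We have $\delta(0)=0$, $\delta_x(0)=-1$, $\delta(1)\le\frac{10}9$ and $17x^2-8x+1>0$. It follows that
$$-\min(x,\tfrac19)\le\delta(x)\le\tfrac{10}9x,\qquad\delta\le0\text{ on }[0,\tfrac14],\qquad\delta\le\tfrac{b-1}2\text{ on }[0,\tfrac12].\tag{6}$$
By the intermediate value theorem, on each gap we can choose $b$ so that
$$\frac{3(b-1)}{2-b}=-\delta(\kappa),\qquad\text{that is,}\qquad\delta(1)+\delta(\kappa)=1.\tag{7}$$
Then $b-1\le\kappa/3$. Set
$$f=(1-s)F(\sigma),\qquad v=(1-\sigma)F(s),\qquad d=\delta(s)+\delta(\sigma).$$
We have $v/f=h(s)/h(\sigma)$, $\ell=-2d$ and $E=4+2d$. By (7), $\ell=-2$ at every knot. Since $L=\partial(\partial-2)(\partial+4)(\partial+6)$,
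$$Lf=64(1+b)\kappa\sigma,\qquad L^*v=64(1+b)\kappa s .$$
In particular $R\ge0$.

Call a gap *long* if $\kappa\le1/200$, and *short* otherwise. On a long gap,
$$H'=16(1+b)\kappa\,(1+b\kappa)(1-s)(1-\sigma)\,(s+\sigma)',$$
and $(1+b\kappa)(1-s)(1-\sigma)\le1$. Hence $H_*=\min H$ satisfies
$$0\le H-H_*\le16(1+b)\kappa(s+\sigma).$$
At a knot $H=24(1-\kappa)^2h(1)h(\kappa)$, and $1\le h(1)h(\kappa)\le1+\kappa$. Therefore $24(1-4\kappa)\le H_*\le24$. On unbounded gaps $H\equiv24$. Where $\xi\le\frac12$ we have $f,v\ge\frac14$, so $R\ge8(1+b)\kappa(s+\sigma)$.

*On each long gap we now multiply both $f$ and $v$ by $(24/H_*)^{1/2}\ge1$*, keeping the notation. This does not change $\ell,\mu,E,N$. It gives
$$0\le H-24\le2R\qquad\text{where }\xi\le\tfrac12.\tag{8}$$

On each gap let $\zeta=\pm y/f$, with the sign chosen so that $\zeta>0$ where $\xi\le\frac14$. In a long gap, call $\{\xi\le\frac14\}$ the *core* and $\{\frac14\le\xi\le\frac12\}$ the *transition zone*. Define two Lipschitz functions $\epsilon,\gamma$ as follows:

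- in the core, $\epsilon=\frac12$ and $\gamma=6-24\xi$;
- in the transition zone, $\epsilon=\frac12\phi^2$ with $\phi=2-4\xi$, and $\gamma=0$;
- elsewhere, including all short gaps, $\epsilon=\gamma=0$.

In the transition zone $|\epsilon'|=\phi(4-2\phi)\le2$. Finally, define $\psi>0$ on $\mathbb R$ by
$$\frac{\psi'}\psi=\ell+\theta,\qquad\theta=\epsilon z,\qquad z=|\zeta|-1,$$
and put $\chi=\psi f/v$ on each gap.

The function $\ell+\theta$ is Lipschitz on $\mathbb R$. By (5), $\psi$ has a finite limit at $-\infty$. It decays exponentially at $+\infty$, because $\theta\to(u_\infty-1)/2<0$. So (2) applies.

### 4.2. Bounds for the coefficients

The function $\beta(x)=4x/(1-x)+2\delta(x)$ is convex and increasing, with $\beta(0)=0$. Substitution gives $\mu=\beta(\sigma)-\beta(s)$ and
$$N=-4+J(s)+J(\sigma)+\beta(s)\beta(\sigma)-12\delta(s)\delta(\sigma),\tag{9}$$
where
$$J(x)=4x\beta_x-\tfrac12\beta^2-6\delta^2-24\delta=\frac1{F(x)}\Big(32x+\frac{8bx^4-16(b-1)x^2}{1-x}\Big)\ge31x .$$
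By (6), $12|\delta(s)\delta(\sigma)|\le15\kappa$. Hence $N\ge-4+J(\xi)$, and also $N\ge-4+62\sqrt\kappa-15\kappa$. Consequently
$$N>0\quad\text{on short gaps, and wherever }\xi\ge\tfrac12.\tag{10}$$

**Lemma 6.** *Put $A=24/M$. In the core,*
$$|\zeta|\le1.37,\qquad3.63\le E\le4,\qquad|\mu|\le4.5\xi,$$
$$A\ge24(1+\xi+3\xi^2),\qquad-4.01+32\xi+56\xi^3\le N\le5.9 .$$
*In the transition zone,*
$$|\zeta|\le2.05,\qquad3.7\le E\le4,\qquad\phi|\mu|\le1.4,$$
$$A\ge\max(35,18\zeta^2),\qquad4.9\le N\le25 .$$
*In both, $\epsilon\zeta^2\le\epsilon/f^2\le1$.*

*Proof.* We have $b-1\le1/600$ and $\eta\le\sqrt\kappa<0.071$. In the core, $\eta\ge4\kappa$ and $\xi+\eta\le\frac14+4\kappa\le0.27$. In the transition zone, $\eta\le0.02$.

Since $h(\xi)\ge h(\eta)$, we have $f\ge(1-\xi)F(\eta)\ge0.98(1-\xi)$. Together with $|y|\le1$ and $\epsilon\le\frac89(1-\xi)^2$, this gives the bounds on $\zeta$ and $\epsilon/f^2$.

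The lower bounds on $E$ follow from $d\ge-\frac19-\eta$. In the core, $d\le0$ by (6). In the transition zone $\delta(\eta)\le\delta(\kappa)\le-3(b-1)$, so again $d\le0$.

We have $|\mu|\le\beta(\xi)$. By convexity $\beta(x)\le4.5x$ on $[0,\frac14]$. Also $8\xi(1-2\xi)/(1-\xi)\le8(3-2\sqrt2)<1.38$. These facts and (6) give the bounds on $\mu$.

Next,
$$A\ge\frac{24(1-4\kappa)}{(1-\eta)(1-\xi)^2(1+\xi-\xi^2)} .$$
In the core, use $(1-\xi)^2(1+\xi-\xi^2)(1+\xi+3\xi^2)\le1$. In the transition zone, use $(1-\xi)^2(1+\xi-\xi^2)\le\min\big(\frac{171}{256},\frac54(1-\xi)^2\big)$.

The lower bounds on $N$ follow from $N\ge-4+J(\xi)$, since $F(\xi)\le1-\frac74\xi^2$ in the core and $F(\xi)\le\frac{57}{64}$ in the transition zone. The upper bounds follow from (9), since $J(x)\le36.2x$ on $[0,\frac14]$, $J\le27.3$ on $[0,\frac12]$, and $\delta(s)\delta(\sigma)\ge0$ in the core. ∎

### 4.3. The nonradial part

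**Lemma 7.** $\displaystyle\Sigma(\psi)\ge-0.28\int\chi M\epsilon\,\zeta'^2$.

*Proof.* We use Lemma 4 with $\lambda=14$:
$$\nu=2+d-\theta/2,\qquad c_1=20-2\nu^2,\qquad c_0=176-6\nu^2-3\nu^4-\nu'^2 .$$
The bounds below, with (6), also show that $0\le\nu\le3$.

*The region $\xi\ge\frac12$.* This region consists of one interval on each side of each knot. These intervals do not overlap, and $\theta=0$ on them. Let $\tau\in[0,T]$, with $T=\frac12\log2$, be the distance to the knot. Put $D=\xi^{7/2}=e^{-7\tau}$. We claim that
$$d\le D,\qquad|d'|\le2D^2+5.2D+2.\tag{11}$$

Let $\delta_1$ be the function $\delta$ for $b=1$, and let $e_0=-\delta(\kappa)\in[0,\frac19]$. By (7),
$$\delta(\xi)-\delta_1(\xi)=\frac{(2+\xi)(b-1)\xi^2}{h(\xi)(1+\xi-\xi^2)}\le e_0\xi^2 .$$
Convexity on $[\kappa,2\kappa]$ and (6) give $\delta(\eta)\le-(2-1/\xi)e_0+(1/\xi-1)/56$. Hence
$$d-\delta_1(\xi)\le\frac{1-\xi}\xi\Big(e_0(1-\xi-\xi^2)+\frac1{56}\Big)\le\frac{1-\xi}{10}.$$
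On the other hand,
$$D-\delta_1(\xi)\ge\frac{2\xi^4}{1+\xi}-\delta_1(\xi)=\frac{\xi(1-\xi)(2\xi^4-2\xi^2+1)}{(1+\xi)(1+\xi-\xi^2)}\ge\frac2{15}(1-\xi).$$
So $d\le D$.

Next, $|d'|=2\xi\delta_x(\xi)-2\eta\delta_x(\eta)$, and
$$2x\delta_x=\frac{2x(bx^2+4bx-1)}{h^2}=2(\delta+2)\Big(\delta+\frac x{2+x}\Big).\tag{12}$$
On $[0,\frac12]$ this quantity lies in $[-\frac18,0.9]$. Since $\delta(\xi)\le D+\frac19$, we get $|d'|\le2(D+\frac{19}9)(D+\frac49)+\frac18$. As $D>0.08$, (11) follows.

Put $q=1-D$. By (11),
$$c_1\ge2+12q-2q^2,\qquad c_0\ge100-\Pi,\qquad\Pi=141D+114D^2+45D^3+7D^4 .$$
Let $\rho(\tau)=\int_0^\tau(\Pi-84)$, so that $c_0+\dot\rho\ge16$. Explicitly,
$$7\rho=141(1-D)+57(1-D^2)+15(1-D^3)+\tfrac74(1-D^4)-588\tau .$$
This gives $-0.3<\rho(T)<-0.2$. Since $\rho$ is concave, $\rho>-0.3$ throughout.

Moreover $7\,d\rho/dq=(\Pi-84)/D$ is concave in $q$, so it lies below its tangent $223-309q$ at $q=0$. Thus $\rho\le32q-22q^2$. For $q\le0.6$ use $\rho\le5.5+10q$, and for $q\ge0.6$ use $\rho\le128/11$. In both cases $\rho^2\le16(2+12q-2q^2)$. So (3) holds, and this region contributes nonnegatively.

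*The region $\xi\le\frac12$.* By (6), (12) and Lemma 6,
$$0\le\nu\le2.3,\qquad|\nu'|\le2.15+\tfrac12\epsilon|\zeta'| .$$
Therefore $c_1>0$ and
$$c_0\ge60-11(2.15)^2-\tfrac{1.1}4\epsilon^2\zeta'^2\ge-0.28\,\epsilon^2\zeta'^2 .$$
By (5), $\sum_wW^2\le\psi=\chi M/f^2$. The lemma now follows from $\epsilon/f^2\le1$. ∎

### 4.4. The radial part

Let $c=6$ where $|\zeta|\le1$, and $c=0$ where $|\zeta|>1$. The function
$$S=z(\gamma-c\epsilon\zeta)\zeta'$$
is Lipschitz, because $z=0$ where $c$ jumps. It vanishes near the knots and tends to zero at $\pm\infty$. Put
$$\Phi=Q+A\theta(\zeta^2-1)-0.28\,\epsilon\zeta'^2+\frac{(\chi MS)'}{\chi M}.$$

**Lemma 8.** *$\Phi\ge0$ almost everywhere.*

*Proof.* Outside the cores and transition zones, $\Phi=\zeta''^2+N\zeta'^2\ge0$ by (10). In a transition zone $\Phi$ is unchanged by $\zeta\mapsto-\zeta$. So we may assume $\zeta\ge0$ at the point considered. Write $p=\zeta'$. Expansion gives
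$$\Phi=\big(\zeta''+\theta p+\tfrac12(\epsilon\zeta p+Gz)\big)^2+Pp^2+Bpz+Cz^2,$$
where
$$\begin{aligned}
G&=\gamma+\zeta\big(\epsilon'-\epsilon(E+c-\theta)\big),\\
P&=N+\gamma+\epsilon E(3\zeta-2)-\epsilon(c+\theta)(2\zeta-1)-\tfrac14\epsilon^2\zeta^2-0.28\epsilon,\\
B&=\gamma'+\mu\gamma+\zeta\big[\epsilon'(E-c-\theta)+\epsilon(N+2E\theta-\theta^2-c\mu-\tfrac12G)\big],\\
C&=A\epsilon(1+\zeta)-\tfrac14G^2 .
\end{aligned}$$
Using Lemma 6, we show that $P,C\ge0$ and $B^2\le4PC$.

For $0\le\zeta\le1$, the expression $P$ is concave in $\zeta$. Evaluating it at $0$ and $1$ gives
$$P\ge N+\gamma-1.39\qquad(\zeta\le1).\tag{13}$$

*Case 1: transition zone, $\zeta\le1$.* Here $-\frac12\le\theta\le0$ and $|G|\le\zeta\phi(4-2\phi+5.25\phi)\le7.25\zeta\phi$. So $C\ge21\zeta^2\phi^2$. Since $0\le N+2E\theta-\theta^2\le N$,
$$|B|\le\zeta\phi\big(2.3(4-2\phi)+\tfrac12N\phi+4.2+1.82\phi\big)\le\zeta\phi(11+N/2).$$
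By (13), it suffices that $(11+N/2)^2\le84(N-1.39)$. This holds at $N=4.9$ and $N=25$, and hence between them.

*Case 2: transition zone, $\zeta>1$.* Here $0\le\theta\le0.53$ and $\phi\zeta\le\sqrt2$. We get $P\ge N$, $|G|\le4\zeta\phi$ and $C\ge14\zeta^2\phi^2$. Also
$$|B|\le\zeta\phi\big(4(4-2\phi)+\tfrac12(N+4.24)\phi+1.42\phi\big)\le\zeta\phi(13.6+N/2).$$
The required inequality $(13.6+N/2)^2\le56N$ holds at $N=4.9$ and $N=25$, and hence between them.

*Preparation for the core.* Here
$$B=B_0+\zeta B_1,\qquad B_0=\gamma'+\mu(\gamma-\tfrac12c\zeta),\qquad2B_1=N+Ez-\tfrac14z^2-\tfrac12G .$$
Both $\gamma'$ and $\mu$ have the sign of $\sigma-s$, and $|\gamma'|=48\xi\ge3|\mu|$. Therefore
$$|B_0|\le48\xi+4.5\xi\gamma=75\xi-108\xi^2 .$$
Define four functions of $\xi$, affine on $[0,\frac18]$ and on $[\frac18,\frac14]$, by the following values.

| $\xi$ | $0$ | $1/8$ | $1/4$ |
|---|---|---|---|
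| $\underline P$ | $0.6$ | $1.6$ | $3.1$ |
| $\underline A$ | $12$ | $13.5$ | $17$ |
| $\overline B_0$ | $0.5$ | $8.2$ | $12.5$ |
| $\overline B_1$ | $5.7$ | $3.6$ | $4.3$ |

Then
$$N+\gamma-1.39\ge\underline P,\qquad A/2\ge\underline A,\qquad|B_0|\le\overline B_0 .$$
The first inequality uses $56\xi^3\ge4(\xi-\frac18)$, and the second uses $36\xi^2\ge16(\xi-\frac18)$. For the third, the parabola $75\xi-108\xi^2$ exceeds its chord on each subinterval by at most $27/64$.

*Case 3: core, $\zeta\le1$.* Here $G=\gamma-\omega\zeta$ with $4.8\le\omega\le5.25$. Hence $-5.63+22\xi\le B_1\le2.77+6\xi$, so $|B_1|\le\overline B_1$. Thus
$$P\ge\underline P,\qquad|B|\le\overline B:=\overline B_0+\zeta\overline B_1,\qquad C\ge\underline C:=\underline A(1+\zeta)-\tfrac14(\gamma-\omega\zeta)^2 .$$
Fix $\omega$. At $\xi=0,\frac18,\frac14$ we have the following values.

| | $\underline C$ is at least | $2\sqrt{\underline P\,\underline C}$ is at least | $\overline B$ equals |
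|---|---|---|---|
| $\zeta=0$ | $3,\ 11.25,\ 17$ | $2.6,\ 8.4,\ 14.5$ | $0.5,\ 8.2,\ 12.5$ |
| $\zeta=1$ | $23.6,\ 25.7,\ 27.1$ | $7.5,\ 12.8,\ 18.3$ | $6.2,\ 11.8,\ 16.8$ |

On each of the two rectangles in the $(\xi,\zeta)$-plane, $\underline C$ is concave in each variable separately, so it is positive. Then $2\sqrt{\underline P\,\underline C}-\overline B$ is also concave in each variable separately. It is positive at the corners, and hence everywhere.

*Case 4: core, $1<\zeta\le1.37$.* Here $P\ge N+\gamma+1.39\ge\underline P+2.7$ and $-2.74\le G\le4.3$. Hence $C\ge19$ and
$$|\zeta B_1|\le0.685\,(5.9+1.48+1.37)<6 .$$
The inequality $(\overline B_0+6)^2\le76(\underline P+2.7)$ holds at the three nodes, and hence between them. ∎

### 4.5. The contradiction

By (8), $R\ge0$ and $\theta\ge-\frac12$, we have on every gap
$$(\theta H+R)\zeta^2\ge24\theta\zeta^2=24\theta(\zeta^2-1)+24\chi'/\chi .$$
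At a finite left endpoint $v/f=h(\kappa)/h(1)\ge1$. At a finite right endpoint $v/f\le1$, and at infinity $v/f\to1$. So $[\chi]_{\partial I}\ge[\psi]_{\partial I}$ on each gap $I$. Lemma 5 now gives
$$\int_I\psi\,yLy\ge[\mathcal B+24\psi]_{\partial I}+\int_I\chi M(\Phi+0.28\,\epsilon\zeta'^2).$$

Sum over the gaps. At $\pm\infty$ we have $\mathcal B+24\psi=24\lim\psi(1-y^2)=0$, by (5) and the decay of $\psi$.

At a finite right endpoint of a gap, $f''/f'=2+2(\log F(\sigma))'\ge2$. At a finite left endpoint, $f''/f'=4+v''/v'=2+2(\log F(s))'\le2$. So each knot contributes
$$\psi y'^2\Big(\frac{f''}{f'}(t_j-)-\frac{f''}{f'}(t_j+)\Big)\ge0 .$$

With (2) and Lemma 7 we obtain $\int\chi M\Phi\le0$. But $\Phi\ge0$ by Lemma 8, and $\Phi\to12(1+u_\infty)(1-u_\infty)^2>0$ as $t\to+\infty$. This contradiction proves Theorem 3. ∎

## 5. Proof of Theorem 1

Let $O$ be open and let $\varphi\in\mathcal H$ be smooth. Let $\varphi_O$ be the element of least norm in $\mathcal H$ that equals $\varphi$ a.e. on $O$. Choose $0\le V_j\in C_c^\infty(O)$ increasing to $\infty$ at every point of $O$. Let $U_j\in\mathcal H$ minimize
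$$\|\Delta U\|_2^2+\int V_j(U-\varphi)^2 .$$
Then $U_j=\Gamma*(V_j(\varphi-U_j))$, and $U_j$ is smooth by elliptic regularity.

The minimum values are at most $\|\Delta\varphi_O\|_2^2$. So every weak limit point of $(U_j)$ equals $\varphi$ on $O$ and has norm at most that of $\varphi_O$. Hence $U_j\rightharpoonup\varphi_O$. Pointwise bounds pass to weak limits almost everywhere, and therefore hold wherever the limit is continuous.

**Potentials.** Let $O$ be the $\varepsilon$-neighbourhood of $K$, and let $\varphi=1$ on $O$. Then $u=1-U_j$ solves $\Delta^2u=-V_ju$. Theorem 3 gives $0\le U_j\le n/4$, so $0\le\varphi_O\le n/4$. As $\varepsilon\downarrow0$ the constraint sets increase, and their union is dense in the set defining $U_K$. Thus $\varphi_O\to U_K$, and $0\le U_K\le n/4$.

**Green functions.** Place the pole at $0\in\Omega$. Let $\varphi$ be smooth and equal to $\Gamma$ outside a ball $B_\varepsilon\Subset\Omega$. Then $G_\Omega(\cdot,0)=\Gamma-U$, where $U$ has least norm in $\varphi+H_0^2(\Omega)$.

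Take $O=\mathbb R^n\setminus Z$, where $Z$ is compact and $\overline{B_\varepsilon}\subset Z\subset\Omega$. With $x^*=x/|x|^2$, consider
$$u(x)=1-\frac{U_j(x^*)}{\Gamma(x^*)}=1-\int|w|^{4-n}|x-w^*|^{4-n}\,V_j(w)(\Gamma-U_j)(w)\,dw .$$
This function is smooth on $\mathbb R^n$ and tends to $1$ at infinity. It is a multiple of the biharmonic Kelvin transform of $\Gamma-U_j$, so $\Delta^2u=-|x|^{-8}V_j(x^*)u$. Theorem 3 gives
$$-\tfrac{n-4}4\,\Gamma\le\Gamma-U_j\le\Gamma .$$
Let $j\to\infty$, and then let $Z$ exhaust $\Omega$, so that $\varphi_O\to U$. This proves the Green function bounds. Boundedness of solutions follows from Hölder's inequality.

**Optimality.** We use two results of Li, both valid for every $n\ge5$.

**(L1)** [1, §2.3 and Lemma 3.3]. There are finite unions $K_i$ of disjoint closed balls, centred on the unit sphere and with radii tending to $0$, such that $U_{K_i}$ converges in $\mathcal H$ and uniformly on $\overline{B_{1/4}}$. The limit is the function of least norm with trace $1$ on the sphere, and its value at $0$ is $n/4$. Being radial and biharmonic in $B_1$, it equals $\frac n4-\frac{n-4}4|x|^2$ there.

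**(L2)** [1, Lemma 4.2]. Let $\Omega\ni0$ be bounded and open, and let $K\not\ni0$ be compact. Let $w\in H^2_0(\Omega)$ be smooth near $0$, with $w(0)\ne0$. Let $w_r$ be its orthogonal projection in $\mathcal H$ onto $H_0^2(\Omega\setminus rK)$. As $r\downarrow0$, we have $w_r\to w$ in $\mathcal H$, and $w_r(rx)\to w(0)(1-U_K(x))$ for $x\notin K$.

By (L1), the constant $n/4$ is optimal. The lower bound $0$ is optimal because $U_K$ decays at infinity.

Fix $x'\ne0$. As $\varrho\to\infty$, $G_{B_\varrho}(0,x')\to\Gamma(x')$, so the upper Green bound is optimal. Apply (L2) to a test function equal to $G_{B_\varrho}(\cdot,x')$ near $0$. This gives
$$G_{B_\varrho\setminus rK_i}(0,x')\to(1-U_{K_i}(0))\,G_{B_\varrho}(0,x')\qquad(r\downarrow0).$$
Letting $i,\varrho\to\infty$ shows that the lower Green bound is optimal. ∎

## 6. Proof of Theorem 2

We adapt Li's iteration [1, §4.2], using a different obstacle at each scale. Let $n=8$ and fix a unit vector $e$. The limit in (L1) is $2-|x|^2$ in $B_1$. Passing to a subsequence, we obtain sets $K_j\subset\{\frac12\le|x|\le2\}$ with
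$$\inf_j\operatorname{cap}_2(K_j)>0,\qquad|U_{K_j}(0)-2|<4^{-j},\qquad U_{K_j}(e/4)>\tfrac74 .$$

Take $0\le g\in C_c^\infty(B_3\setminus\overline{B_2})$ whose solution $u_0$ in $\Omega_0=B_4$ satisfies $u_0(0)=1$. This is possible because the Green function of a ball is positive [6].

Put $r_0=1$, $\Omega_j=\Omega_{j-1}\setminus r_jK_j$ and $x_j=r_je/4$. Let $u_j$ be the solution in $\Omega_j$; it is the projection of $u_{j-1}$ onto $H^2_0(\Omega_j)$. By (L2) and interior estimates, we can choose $r_j\le r_{j-1}/20$ successively so that
$$\Big|\frac{u_j(0)}{u_{j-1}(0)}+1\Big|<4^{-j},\qquad\frac{u_j(x_j)}{u_{j-1}(0)}<-\frac34,\qquad|u_j(x_i)-u_{j-1}(x_i)|<4^{-j}\quad(1\le i<j).$$
Then $(-1)^ju_j(0)\ge\prod_{i\ge1}(1-4^{-i})\ge\frac23$, and so $(-1)^ju_j(x_j)\ge\frac12$.

Let $\Omega=B_4\setminus(\{0\}\cup\bigcup_jr_jK_j)$. This set is open and connected, since the removed balls are disjoint and accumulate only at $0$. It contains each ball $B(x_j,r_j/8)$, so $x_j\to0$ nontangentially.

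Cutting off near the origin and using the Hardy–Rellich inequalities gives $\bigcap_jH_0^2(\Omega_j)=H_0^2(\Omega)$. Hence $u_j$ converges in $\mathcal H$ to the solution $u$ in $\Omega$. By interior estimates it also converges at each $x_i$. Therefore
$$(-1)^ju(x_j)\ge\frac12-\sum_{i>j}4^{-i}\ge\frac5{12}\qquad(j\ge1),$$
so $u(x_j)$ has no limit.

Finally, for $2r_j<r<4r_j$ the set $\overline{B_r}\setminus\Omega$ contains $r_jK_j$. By scaling, the capacity ratio in (1) is bounded below on these disjoint intervals, uniformly in $j$. So (1) holds. ∎

## References

1. H. Li, *Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity*, arXiv:2611.39554 (2026).
2. V. Maz'ya, *Behaviour of solutions to the Dirichlet problem for the biharmonic operator at a boundary point*, Equadiff IV, Lecture Notes in Math. 703, Springer, 1979, 250–262.
3. V. Maz'ya, *The Wiener test for higher order elliptic equations*, Duke Math. J. 115 (2002), 479–512.
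4. V. Maz'ya, *On the Wiener type regularity of a boundary point for the polyharmonic operator*, Appl. Anal. 71 (1999), 149–165.
5. V. Maz'ya, *Seventy five (thousand) unsolved problems in analysis and partial differential equations*, Integral Equations Operator Theory 90 (2018), article 25.
6. T. Boggio, *Sulle funzioni di Green d'ordine $m$*, Rend. Circ. Mat. Palermo 20 (1905), 97–135.
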